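\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\title{Finite Time Singularities for the Inclined Rayleigh--Taylor Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two incompressible ideal fluids of different densities are released from rest under gravity, without surface tension. Their interface is a small sinusoidal perturbation of a straight line. For every density ratio, and every nonzero inclination of the line with the heavier fluid on top, we prove that the curvature becomes infinite in finite time. We find the singular time up to an error that vanishes with the amplitude. The singularity has order $3/2$, occurs at one point per period, and appears while the interface is still nearly straight.
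\end{abstract}

\section{Introduction}

The Rayleigh--Taylor problem describes the interface between two incompressible, inviscid fluids of different densities under gravity. In each fluid,
\[
\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)=-\nabla p+\rho\,\mathbf g,\qquad \nabla\cdot\mathbf u=0 .
\]
The flow is irrotational away from the interface. The pressure and the normal velocity are continuous across it.

We identify the plane with $\mathbb C$ and parametrize the interface by $z(\alpha,t)$, with $z(\alpha+2\pi,t)=z(\alpha,t)+2\pi$. The density is $\rho_\pm$ on the side $\Im z\to\pm\infty$, and $\rho_+>\rho_->0$. We write the Atwood number as
\[
A=\frac{\rho_+-\rho_-}{\rho_++\rho_-}=\sin\varphi,\qquad b=\cos\varphi,\qquad 0<\varphi<\frac\pi2 .
\]
The vorticity is concentrated on the curve, with amplitude $\omega(\alpha,t)$. By the Biot--Savart law, the conjugate of the mean of the two velocities at the interface is the Birkhoff--Rott integral $W=\cC[\omega]$, where
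\[
\cC[F](\alpha)=\frac1{4\pi i}\,\mathrm{p.v.}\!\int_0^{2\pi}F(\alpha')\cot\frac{z(\alpha)-z(\alpha')}2\,d\alpha' .
\]
This law gives the two fluids opposite velocities at infinity, as in a long closed tube.

Let $\mathbf g=-|\mathbf g|(\sin\vartheta,\cos\vartheta)$ with $0<\vartheta<\pi$. Thus $\vartheta$ is the inclination of the real axis, and the heavier fluid is on top when $\vartheta<\pi/2$. Choose the unit of time so that $Ab|\mathbf g|\sin\vartheta=1$. The kinematic condition and Bernoulli's law then read (see \cite{BMO} and \cite[Section 3.2]{BL})
\begin{align}
z_t&=\overline W+\lambda z_\alpha,\label{eq:z}\\
\mu&=\omega-2A\Re(Wz_\alpha),\label{eq:omega}\\
\mu_t&=\partial_\alpha\Big(\lambda\mu+\frac{A\omega^2}{4|z_\alpha|^2}-A|W|^2\Big)+\frac2b\big(\Re z_\alpha+\cot\vartheta\,\Im z_\alpha\big).\label{eq:mu}
\end{align}
The real function $\lambda$ only affects the parametrization. A straight interface released from rest stays straight and carries the shear
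\[
\omega=U(t)=2t/b .
\]
This is the basic flow of tilted tank experiments such as \cite{Th}.

The Rayleigh--Taylor problem is locally solvable for analytic data \cite{SS} and ill-posed in Sobolev spaces \cite{Eb}. Solutions slightly more regular than $C^1$ are smooth wherever the shear is nonzero \cite{KL}. The question whether analytic interfaces break down goes back to Birkhoff \cite{Bi}.

For equal densities and constant shear, Moore \cite{Mo} predicted a curvature singularity of order $3/2$ by a formal expansion; see also \cite{CBT,Kr}. In that setting Caflisch and Orellana \cite{CO1} proved existence until almost the predicted time. Singular solutions were constructed in \cite{CO2,DR} by prescribing the singularity and reversing time, so that the initial state is an output of the construction. See \cite{BL,Wu} for surveys.

For unequal densities, Baker, Caflisch and Siegel \cite{BCS} used an approximate system and computations to predict that branch points form in the complex plane and reach the interface. A weakly nonlinear theory with constant shear is given in \cite{ZK}. We know of no earlier proof that two fluids of positive density, released from rest, form a singularity. We give one here for the full system \eqref{eq:z}--\eqref{eq:mu} with an inclined interface. The inclination may be arbitrarily small, but the exactly horizontal case considered in \cite{BCS} is not covered.

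Our starting point is the method of Patel and Shankar \cite{PS} for the Muskat problem with a permeability jump, which builds on \cite{CCGS}. They expand the Birkhoff--Rott integrals in Fourier $L^1$ norms with a moving exponential weight, solve implicitly for the vorticity, and absorb the nonlinear terms into a first order linear term. They also use that the field induced across a gap can absorb derivatives. Here these estimates carry the solution from rest until the shear is strong, and afterwards control its decaying part. Our gap separates a complex singularity from its mirror image, and it closes at the singular time.

The growing part is followed along complex characteristics, as was done for approximate systems in \cite{BCS,CO1}. For $A=0$ our Riemann invariants are the combinations of $\log z_\alpha$ that appear in \cite{Wu}. The use of domains with a re-entrant corner to estimate Fourier coefficients comes from \cite{FO}.

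\section{Main Results}

For $F=\sum_k\hat F(k)e^{ik\alpha}$ and $\varrho\ge0$, let
\[
\|F\|_{\cF^n_\varrho}=\sum_k|k|^ne^{\varrho|k|}|\hat F(k)|\qquad(0^0=1).
\]
We identify solutions that differ by a reparametrization. A solution is \emph{analytic} if, with $\lambda=0$, the functions $z-\alpha$ and $\omega$ are $C^1$ in time with values in $\cF^0_\varrho$, for some $\varrho>0$ on each compact time interval. We take the data
\begin{equation}\label{data}
z(\alpha,0)=\alpha+if_0(\alpha),\quad \omega(\alpha,0)=0,\qquad |\hat f_0(1)|=\frac\epsilon2,\quad |\hat f_0(k)|\le(M\epsilon)^k\ \ (k\ge2),
\end{equation}
with $f_0$ real. The main example is $f_0=\epsilon\sin\alpha$.

The mean of $\omega$ is $U(t)$, as we check in Section \ref{sec:linear}. When $\omega>0$ we may therefore use the circulation parameter $\gamma$, defined up to its origin by $d\gamma=\omega\,d\alpha/U$. We write
\[
z_\gamma=e^{\ell+i\theta},
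\]
so that $\theta$ is the tangent angle and $\mathsf k=e^{-\ell}\theta_\gamma$ is the curvature. Define $\nu$ and $N=N(\epsilon)$ by
\begin{equation}\label{N}
\nu=\frac{\cot\vartheta}{4b}-\frac14,\qquad 1+\frac N2+(1+\nu)\log N=\log\frac{2(1+\nu)\Gamma(\nu+\frac12)}{\sqrt\pi\,\epsilon}.
\end{equation}

\begin{theorem}\label{main}
Let $0<A<1$ and $M\ge1$. Suppose that $\nu>-\frac12$, which holds in particular for $0<\vartheta\le\pi/2$. For all sufficiently small $\epsilon$, the system \eqref{eq:z}--\eqref{eq:mu} with data \eqref{data} has a unique maximal analytic solution. Its lifespan $T$ is finite, and the following hold.
\begin{enumerate}
\item[(i)] $T^2=N+o(1)$.
\item[(ii)] The interface remains a graph over the real axis, with slope $O(T^{-2})$. For a suitable choice of the origin of $\gamma$ at each time, $z_\gamma$ converges uniformly as $t\uparrow T$. The limit is in $C^{1/2}$ and is analytic for $\gamma\notin2\pi\mathbb Z$.
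\item[(iii)] Let $\zeta=T^2-t^2-2i\gamma$. For $t\le T$ and $0<|\zeta|\le1$,
\begin{equation}\label{curv}
\mathsf k(\gamma,t)=-\frac{2(1+\nu)}{T^2}\Big[\Im\big(e^{-i\varphi}\zeta^{-1/2}\big)+o(1)|\zeta|^{-1/2}+O(1)\Big].
\end{equation}
\item[(iv)] For all $k\ge1$,
\[
\hat\theta(k,T)=\frac{(1+\nu)e^{-i\varphi}}{T^2}\,\frac{k^{k-1}}{e^kk!}\,\big(1+o(1)\big).
\]
\end{enumerate}
Here $o(1)$ tends to zero with $\epsilon$, uniformly in $f_0$, $\gamma$, $t$ and $k$.
\end{theorem}

\begin{remark}
By \eqref{curv}, the curvature at $\gamma=0$ blows up at the rate $(T-t)^{-1/2}$. At time $T$ its leading term is
\[
\frac{1+\nu}{T^2}\,\frac{A-\sqrt{1-A^2}\,\sgn\gamma}{|\gamma|^{1/2}} .
\]
So the curvature changes sign across the singularity if $A<1/\sqrt2$, and keeps its sign if $A>1/\sqrt2$. Such a change of type was found formally, for constant shear, in \cite{ZK}.
\end{remark}

The proof uses an auxiliary small parameter $\eta>0$. Constants in $C$, $O(\cdot)$ and $\asymp$ depend only on $A,\vartheta,M$. Constants in $\lesssim$ may also depend on $\eta$. We fix $\eta$ first and then take $\epsilon$ small, so that
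\[
\delta=1/N
\]
is as small as we please in terms of $\eta$. We write $P_+$, $P_-$, $P_{\le0}$ for the projections onto positive, negative and nonpositive frequencies, and $F_\pm=P_\pm F$.

We need a few preliminary facts. The space $\cF^0_\varrho$ is a Banach algebra, and
\begin{equation}\label{product}
\|FG\|_{\cF^1_\varrho}\le\|F\|_{\cF^0_\varrho}\|G\|_{\cF^1_\varrho}+\|F\|_{\cF^1_\varrho}\|G\|_{\cF^0_\varrho}.
\end{equation}
The next lemma is the multiplier estimate of \cite{CCGS,PS}; see also \cite{DR}.

\begin{lemma}\label{lem:expand}
Let $p=z_\alpha-1$ with $\|p\|_{\cF^0_0}<1$. Then $\cC=\sum_{n\ge0}\cC_n$, where $\cC_n$ has degree $n$ in $p$ and
\[
\widehat{\cC_0[F]}=-\tfrac12\sgn(k)\hat F,\qquad |\widehat{\cC_n[F]}|\le\tfrac12(\ast^n|\hat p|)\ast|\hat F| .
\]
\end{lemma}

\begin{proof}
Unfolding the cotangent gives
\[
\cC[F](\alpha)=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{\mathbb R}\Big(1+\int_0^1p(\alpha-x\beta)\,dx\Big)^{-1}F(\alpha-\beta)\,\frac{d\beta}\beta .
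\]
Expand the geometric series. If $F$ has frequency $k_0$ and the factors $p$ have frequencies $k_1,\dots,k_n$, the multiplier is $\frac12(-1)^{n+1}\int_{[0,1]^n}\sgn(k_0+\sum x_lk_l)\,dx$.
\end{proof}

The singularity is modelled on the function $\mathcal T(\zeta)=\sum_{k\ge1}k^{k-1}e^{-k}\zeta^k/k!$. It extends holomorphically to $\mathbb C\setminus[1,\infty)$, solves $\mathcal Te^{1-\mathcal T}=\zeta$, and satisfies $1-\mathcal T(e^x)=\sqrt{-2x}+O(|x|)$ near $x=0$; see \cite{Lam}. For $0\le\tau\le1$ we always write $s=1-\tau$. Put
\[
a(\xi,\tau)=\tau^{-1}\mathcal T(e^{\xi-\xi_b}),\qquad \xi_b=-\log\tau-s\ge s^2/2,\qquad a(\xi,0)=e^\xi .
\]
Then $\log a=\xi+\tau(a-1)$, and therefore
\begin{equation}\label{model}
a_\xi=\frac a{1-\tau a},\qquad a_\tau=(a-1)a_\xi,\qquad a(0,\tau)=1 .
\end{equation}
Functions of $\xi$ will be $2\pi i$-periodic. Accordingly, $|\xi|$, $|\Im\xi|$ and all distances are taken modulo $2\pi i$. Set
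\[
j=s+\min(|\xi|,1)^{1/2}.
\]

\begin{lemma}\label{lem:model}
In the region $\Re\xi\le s^2/3+|\Im\xi|$ we have
\[
|a|\asymp|e^\xi|,\qquad |1-\tau a|\asymp s+|1-a|\asymp j,\qquad |a_\xi|\asymp|e^\xi|/j .
\]
On the line $\Re\xi=s^2/4$ we have $|a|\le4/3$ and $\Re(1-a)+s/2\asymp j$.
\end{lemma}

\begin{proof}
The point $x=\xi-\xi_b$ satisfies $\Re x\le|\Im x|-\xi_b/3$. So it lies in a fixed sector avoiding the cut, and $|x|\asymp|\xi|+\xi_b$. In this sector $|\mathcal T(e^x)|\asymp|e^x|$ and $|1-\mathcal T(e^x)|\asymp\min(|x|,1)^{1/2}$. The first claims follow, since $\min(\xi_b,1)\asymp s^2$ and $1-\tau a=(1-a)+sa$.

For the second, note that $\log(1+s/3)-\tau s/3\ge5s^2/18$, so $a(s^2/4,\tau)\le1+s/3$. The series of $a$ in $e^\xi$ has nonnegative coefficients, hence $|a|\le1+s/3$ on the line. Write $1-a=x_1+ix_2$, so that $x_1\ge-s/3$. The identity $(1-x_1)^2+x_2^2=e^{s^2/2-2\tau x_1}$ gives $x_2^2\le C(s^2+x_1^2)$. Thus $j\asymp s+|x_1|\asymp x_1+s/2$.
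\end{proof}

\subsubsection*{Outline of the Paper}
Section \ref{sec:linear} follows the solution from rest up to a small fixed fraction of its lifespan. Section \ref{sec:complex} continues the equations into the complex domain and estimates their nonlocal terms. Sections \ref{sec:decay} and \ref{sec:grow} treat the decaying and the growing parts of the solution. Section \ref{sec:proof} combines them in a fixed point argument and proves Theorem \ref{main}.

\section{Vorticity and the Linear Stage}\label{sec:linear}

In this section $\lambda=0$. The principal value of $\int\cot\frac{z-z'}2\,dz$ over a period vanishes, so $Wz_\alpha$ has mean zero. By \eqref{eq:omega} and \eqref{eq:mu}, both $\omega$ and $\mu$ have mean $U$. Put $\langle t\rangle=\max(1,t)$ and
\[
z_\alpha-1=p_1+ip_2,\qquad p_3=(\mu-U)/\langle t\rangle,\qquad X=(p_1,p_2,p_3).
\]
These are real functions with mean zero.

Since $\cC_0[\omega]$ is purely imaginary, the last term of \eqref{eq:omega} has no part of degree zero in $p$. By Lemma \ref{lem:expand}, we can solve \eqref{eq:omega} for $\omega$ by a Neumann series. Then $\omega$ and $W$ are power series in $p$ that are linear in $\mu$. The system becomes
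\begin{equation}\label{Xeq}
X_t=\mathcal L(t)X+\langle t\rangle\,\partial_\alpha\sum_{n\ge2}\mathcal N_n(t;X),
\end{equation}
where $\mathcal N_n$ is an $n$-linear Fourier multiplier bounded by $C^n$, uniformly in $t$.

At a frequency $k>0$, the linear part of $\omega/|z_\alpha|-U$ is $\varpi=\langle t\rangle p_3-Up_1+iAUp_2$. The linear system is
\[
\partial_tp_1=-\frac{kU}2p_2,\qquad \partial_tp_2=\frac k2\varpi,\qquad \partial_t(\langle t\rangle p_3)=\frac{ikAU}2\varpi+\frac2b(p_1+p_2\cot\vartheta).
\]
It implies
\begin{equation}\label{varpi}
\partial_t\varpi=ikAU\varpi+\Big(\frac{kU^2}2+\frac2b(iA+\cot\vartheta)\Big)p_2 .
\end{equation}
Hence $P=e^{-ikAt^2/(2b)}p_2$ solves Weber's equation $P''=(k^2t^2+(4\nu+1)k)P$. For $k=1$, the solution with $P(0)=1$ and $P'(0)=0$ is $e^{-t^2/2}\,{}_1F_1(\nu+\frac12;\frac12;t^2)$. As $t\to\infty$,
\begin{equation}\label{kummer}
P=\frac{\sqrt\pi}{\Gamma(\nu+\frac12)}\,t^{2\nu}e^{t^2/2}\big(1+O(t^{-2})\big),\qquad P'=tP\big(1+O(t^{-2})\big).
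\end{equation}

\begin{lemma}\label{lem:prop}
There are constants $C_1,t_1$ such that, with $E(t)=t^2/2+C_1\min(t,t_1)$, the propagator of $\mathcal L$ at frequency $k\ne0$ satisfies
\[
|S_k(t,t')|\le C\,\big(\langle t\rangle/\langle t'\rangle\big)^{2\nu}e^{|k|(E(t)-E(t'))},\qquad 0\le t'\le t .
\]
\end{lemma}

\begin{proof}
By reality we may take $k>0$. For $t\ge1$ we have $\mathcal L=ktM_0+t^{-1}M_1$ with constant matrices. The eigenvalues of $M_0$ are $0$ and $\pm1+iA/b$. For $1+iA/b$, the left eigenvector is $\varpi/U+e^{-i\varphi}p_2$, and the right eigenvector has $\varpi/U=e^{i\varphi}p_2$. By \eqref{varpi}, the corresponding diagonal entry of $M_1$ is $(\cot\vartheta-b)/(2b)=2\nu$.

Diagonalize $M_0$, and remove the off-diagonal part of $M_1$ by a substitution $I+M_2/(kt^2)$. This leaves an error $O(t^{-3})$, uniformly in $k$. For $t\ge t_1$ with $t_1$ large, the norm of the new unknown therefore grows at most at the rate $kt+2\nu/t+Ct^{-3}$. For $t\le t_1$, use $|\mathcal L|\le C_1k$.
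\end{proof}

In the circulation parameter we use the variable $y=i\gamma$, so that positive frequencies are the functions $e^{ky}$ with $k\ge1$. Introduce
\begin{equation}\label{uv}
u=\frac{e^{i\varphi}\ell-\theta}b,\quad v=\frac{e^{-i\varphi}\ell+\theta}b,\qquad\text{that is,}\qquad 2\ell=u+v,\quad 2\theta=e^{i\varphi}v-e^{-i\varphi}u .
\end{equation}
Define $\sigma_0$ by $\sigma_0^{1+\nu}=\eta N^{1+\nu}$, and put
\[
t_0=\sqrt{\sigma_0},\qquad d_0=\tfrac12(N-\sigma_0)+1,\qquad \delta_0=\sigma_0^\nu N^{-1-\nu}.
\]
Note that $\delta\lesssim\delta_0\lesssim\delta$.

\begin{proposition}\label{prop:linear}
There is an analytic solution on $[0,t_0]$, and its slope is $O(e^{-N/4})$. At time $t_0$, for a suitable origin of $\gamma$ and for $\Re y\le d_0+6$,
\begin{equation}\label{start}
u_+=-2(1+\nu)\delta_0\,e^{y-d_0}\big(1+O(\eta)\big),\qquad v_+=O\big(\eta\delta_0|e^{y-d_0}|\big).
\end{equation}
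\end{proposition}

\begin{proof}
Let $I(t)=\int_0^t\langle t'\rangle^{1+2\nu}dt'$, so that $I(t_0)\asymp\eta N^{1+\nu}$. Take the radius
\[
\varrho(t)=d_0+10+E(t_0)-E(t)-I(t)/I(t_0).
\]
It decreases from $N/2+O(1)$ to $d_0+9$. As in \cite{DR}, we put the supremum in time inside the sum:
\[
\|X\|_*=\sum_k\ \sup_{t\le t_0}\ \langle t\rangle^{-2\nu}e^{\varrho(t)|k|}|\hat X(k,t)| .
\]
By \eqref{N}, $\epsilon e^{N/2}\asymp N^{-1-\nu}$. So the linear solution has norm $O(N^{-1-\nu})$, and its modes with $|k|\ge2$ contribute $O(N^{-2-2\nu})$.

On a ball of radius $CN^{-1-\nu}$, the quantity $\langle t\rangle^{2\nu}\|X\|_*$ is small for all $t\le t_0$. Hence the series in \eqref{Xeq} is $O(\|X\|_*^2)$ in the analogous norm with weight $\langle t\rangle^{-4\nu}$, and differences obey the corresponding bound. In Duhamel's formula the derivative is absorbed by the decrease of the radius:
\[
\int_0^t|k|\,\langle t'\rangle^{1+2\nu}e^{-|k|(I(t)-I(t'))/I(t_0)}\,dt'\le I(t_0).
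\]
By Lemma \ref{lem:prop}, the Duhamel map is a contraction with constant $O(I(t_0)N^{-1-\nu})=O(\eta)$. This gives the solution and the bound on its slope. At time $t_0$, in the strip $|\Im\alpha|\le d_0+9$, we have $X=O(\delta_0)$, and $X$ differs by $O(\eta\delta_0)$ from the modes $\pm1$ of the linear solution.

In this strip $\gamma=\alpha+O(\delta_0)$. Since $z_\gamma=Uz_\alpha/\omega$, we get $\theta=p_2+O(\delta_0^2)$ and $\ell=-\varpi/U+O(\delta_0^2)$ for $|\Im\gamma|\le d_0+7$. By \eqref{kummer}, the linear mode $k=1$ satisfies $\varpi/U=e^{i\varphi}p_2(1+O(t_0^{-2}))$. Up to the errors in \eqref{start}, it therefore gives $v_+=0$ and $u_+=-2e^{i\varphi}\theta_+$. Its contribution to $|u_+|$ is $\epsilon P(t_0)|e^y|$. Now \eqref{N} and \eqref{kummer} give the modulus in \eqref{start}, and a translation of $\gamma$ fixes the phase.
\end{proof}

\section{The Interface in the Complex Domain}\label{sec:complex}

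\subsection{Riemann Invariants}

From now on we use the parameter $\gamma$, so that $\omega\equiv U$, and the time $\sigma=t^2$. Put $B=\cC[1]$, $\lambda=U\cV$ and $c=\frac12e^{-2\ell}$. Equation \eqref{eq:z} becomes
\begin{equation}\label{zsigma}
b\,z_\sigma=\mathcal Z,\qquad \mathcal Z=\overline B+\cV z_\gamma .
\end{equation}
Differentiation under the integral gives $\partial_t(Bz_\gamma)=\partial_\gamma(z_tB-\cC[z_t])$. Hence, given \eqref{zsigma}, equation \eqref{eq:mu} is equivalent to
\begin{equation}\label{bern}
\partial_\gamma\Big(\cV+A|B|^2+\frac{Ac}2-2A\Re\cC[\mathcal Z]\Big)=\frac b{2\sigma}\cG,
\end{equation}
where $\cG=1-2A\Re(Bz_\gamma)-\Re z_\gamma-\cot\vartheta\,\Im z_\gamma$ has mean zero. The mean of $\cV$ only moves the origin of $\gamma$. We fix it by requiring that
\[
V=\cV+Ac
\]
has mean zero.

We call the line $\Re y=0$ the axis. The continuation of $\overline F$ from the axis is $F^*(y)=\overline{F(-\bar y)}$. Let $L_1=\ell+i\theta$, $L_2=\ell-i\theta$, $Z_1=iz$ and $Z_2=iz^*$, so that $\partial_yZ_n=e^{L_n}$. For a periodic contour $\Lambda$ to the left of the axis, oriented upwards, define
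\begin{align*}
\cR_n[F](y)&=\frac1{4\pi i}\int_\Lambda F(y')\coth\frac{Z_n(y)-Z_n(y')}2\,dy',\\
\cK_n[F](y)&=\frac{e^{L_n(y)}}{2\pi i}\int_\Lambda\frac{F(y')\,dy'}{e^{Z_n(y)-Z_n(y')}-1}.
\end{align*}
Moving the contour off the axis produces half a residue. Together with an integration by parts, this gives
\begin{equation}\label{plemelj}
\begin{gathered}
\cC[F]=\cR_1[F]-\tfrac12e^{-L_1}F,\qquad \cC[F]^*=\tfrac12e^{-L_2}F^*-\cR_2[F^*],\\
\partial_y\cR_n[F]=\cK_n[\partial_y(e^{-L_n}F)] .
\end{gathered}
\end{equation}
Let $R_n=\cR_n[1]$. Then $B=R_1-\frac12e^{-L_1}$ and $B^*=\frac12e^{-L_2}-R_2$. Substitution yields
\[
|B|^2+\frac c2-2\Re\cC[\mathcal Z]=c-R_1R_2-\cR_1[\mathcal Z]+\cR_2[\mathcal Z^*].
\]
So \eqref{bern} becomes
\begin{align}
V_y&=A\,\partial_y(R_1R_2)+A\cK_1[\partial_y(e^{-L_1}B^*+\cV)]-A\cK_2[\partial_y(e^{-L_2}B+\cV)]-\frac{ib}{2\sigma}\cG,\label{Veq}\\
\cG&=1-A(R_1e^{L_1}-R_2e^{L_2})-e^\ell(\cos\theta+\cot\vartheta\sin\theta).\label{Geq}
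\end{align}
Differentiating \eqref{zsigma} and its conjugate, we obtain
\begin{equation}\label{Leq}
\begin{aligned}
b\,\partial_\sigma L_1&=i\cV\partial_yL_1-ic\,\partial_yL_2+i\cV_y-ie^{-L_1}\partial_yR_2,\\
b\,\partial_\sigma L_2&=i\cV\partial_yL_2+ic\,\partial_yL_1+i\cV_y+ie^{-L_2}\partial_yR_1 .
\end{aligned}
\end{equation}
Here $\cV_y=V_y+2Ac\,\ell_y$. Since $2iA=e^{i\varphi}-e^{-i\varphi}$, the variables \eqref{uv} diagonalize this system:
\begin{equation}\label{riemann}
u_\sigma=c_1u_y+\frac{ie^{i\varphi}}{b^2}V_y+S_1,\qquad v_\sigma=-c_2v_y+\frac{ie^{-i\varphi}}{b^2}V_y+S_2 .
\end{equation}
The speeds are $c_1=c+iV/b$ and $c_2=c-iV/b$. The terms $S_1,S_2$ are constant linear combinations of $e^{-L_2}\partial_yR_1$ and $e^{-L_1}\partial_yR_2$.

\subsection{A Class of Interfaces}

Let $\sigma_*\in[N-1,N+1]$ be a candidate for $T^2$, and set
\[
\tau=\frac{\sigma^{1+\nu}-\sigma_0^{1+\nu}}{\sigma_*^{1+\nu}-\sigma_0^{1+\nu}},\qquad \tau'=\frac{d\tau}{d\sigma}.
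\]
Then $\delta\lesssim\tau'\lesssim\delta$ and $\tau''=\nu\tau'/\sigma$. Let $\sigma_N(\tau)$ be the inverse function when $\sigma_*=N$. Define
\[
m(\tau)=(1+N\tau)^{-1/2}+(Ns)^{-1/2},\qquad \chi(\tau)=1-N^{1/4}\int_0^\tau m .
\]
Note that $m\ge\delta^{1/2}$ and $\int_0^1m\le4\delta^{1/2}$. We work in the shrinking domains
\[
\Omega_\tau=\big\{\Re\xi<\chi(\tau)\,(s^2/4+\kappa|\Im\xi|)\big\}.
\]

\begin{lemma}\label{lem:out}
There are small absolute constants $\kappa,c_0>0$ such that the following holds for large $N$. First, $|a|\le2$ in $\Omega_\tau$. Second, suppose that a $C^1$ curve $\xi(\tau)$ meets $\partial\Omega_\tau$ at a time $\tau<1$, and that at this time
\[
|\dot\xi+a-1|\le c_0j+N^{1/8}m|\xi| .
\]
Then the curve is outside the domain immediately afterwards.
\end{lemma}

\begin{proof}
A boundary point is at horizontal distance $O((\kappa+N^{-1/4})j^2)$ from the line $\Re\xi=s^2/4$. Over this distance $a$ changes by $O((\kappa+N^{-1/4})j)$. For small $\kappa$, Lemma \ref{lem:model} gives $|a|\le2$ and
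\[
\Re(1-a)-\kappa|1-a|+\chi s/2\ge3c_0j\qquad\text{on }\partial\Omega_\tau .
\]
The right derivative of $\Re\xi-\chi(s^2/4+\kappa|\Im\xi|)$ along the curve is then at least
\[
c_0j-2N^{1/8}m|\xi|+N^{1/4}m\,(s^2/4+\kappa|\Im\xi|).
\]
This is positive, because $|\xi|\le s^2/4+2|\Im\xi|$ on the boundary.
\end{proof}

Let $\cX$ be the set of $(\sigma_*,y_*,w,v_+)$ with the following properties. First, $|\sigma_*-N|\le1$. Second, $y_*:[0,1]\to\mathbb C$ is Lipschitz and
\begin{equation}\label{class1}
\Re y_*(1)=0,\qquad |y_*(0)-d_0|\le1,\qquad |\partial_\tau y_*+\tfrac12\partial_\tau\sigma_N|\le N^{1/2}.
\end{equation}
Third, $w$ and $v_+$ are continuous on $\{(\xi,\tau):0\le\tau<1,\ \xi\in\Omega_\tau\}$, holomorphic and periodic in $\xi$, vanish as $\Re\xi\to-\infty$, and satisfy
\begin{equation}\label{class2}
|w_\xi|\le2|a_\xi|,\qquad |\partial_\xi v_+|\le K_0\,\delta\min\big(|a_\xi|,\,m|e^\xi|\big).
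\end{equation}
The constant $K_0=K_0(\eta)$ is fixed in Section \ref{sec:decay}.

An element of $\cX$ determines a curve at each time, up to translation. Put $\xi=y-y_*$ and define $u_+$ by
\begin{equation}\label{wdef}
\tfrac12e^{-u_+}=\tfrac12+\tau'w .
\end{equation}
Obtain $\ell_+,\theta_+$ from \eqref{uv}. Let $\ell=\ell_++\ell_+^*+\hat\ell(0)$ and $\theta=\theta_++\theta_+^*+\hat\theta(0)$, with the small real constants for which $e^{\ell+i\theta}$ has mean one. Integrating \eqref{class2} from $-\infty$ gives
\begin{equation}\label{sup}
|u_+|\lesssim\delta|e^\xi|,\qquad |v_+|\lesssim\delta\min(1,m)|e^\xi|,\qquad |\hat\ell(0)|+|\hat\theta(0)|\lesssim\delta^2 .
\end{equation}
Until Section \ref{sec:proof} we fix an element of $\cX$. It is not assumed to solve the equations.

\subsection{Estimates Across the Gap}

Let $d=\Re y_*$ and $h=d+|\xi|$. By \eqref{class1}, $|\partial_\sigma y_*+\frac12|\lesssim\delta^{1/2}$ and $Ns\lesssim d\lesssim Ns$. For $-1\le r\le1$, let
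\[
\Lambda_r=\big\{\Re y=r\,(d+\tfrac\kappa2|\Im\xi|)\big\}.
\]
Let $D_r$ be the part of $y_*+\Omega_\tau$ on or to the right of $\Lambda_r$. In $D_r$ we have $h\le C(1+d)\lesssim N$. In $\cR_n$ and $\cK_n$ we take $\Lambda=\Lambda_{-3/4}$.

We record three elementary bounds. Between $\Lambda_{-3/4}$ and $\Lambda_{3/4}$ we have $|\xi|\asymp h$, so
\begin{equation}\label{inner}
|a_\xi|\le Ch^{-1/2}(1+h)^{-1}\qquad\text{there}.
\end{equation}
Next, each point of $D_r$ lies on a periodic Lipschitz graph in $D_r$. Integrating along it gives
\begin{equation}\label{osc}
|F_y|\le h^{-1/2}\text{ in }D_r\quad\Longrightarrow\quad|F-\hat F(0)|\le C(1+d)^{-1/2}\text{ in }D_r .
\end{equation}
Finally, moving the contour in the formula for the Fourier coefficients of $F_y$ gives, for $k\ge1$,
\begin{equation}\label{fourier}
|F_y|\le h^{-1/2}\text{ on }\Lambda_{\pm3/4}\quad\Longrightarrow\quad|\hat F(\pm k)|\le Ck^{-3/2}e^{-3kd/4}.
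\end{equation}

For a periodic holomorphic function on some $D_r$ we write
\begin{align*}
F\in\cM&\quad\text{if}\quad|F|\lesssim1,\quad |F_y|\lesssim|a_\xi|+h^{-1},\\
F\in\cQ&\quad\text{if}\quad|F|\lesssim h^{-1/2},\quad |F_y|\lesssim h^{-1/2}|a_\xi|+h^{-3/2}.
\end{align*}
Then $\cM$ is an algebra, $\cM\cQ\subset\cQ$, and $\delta\cM\subset\cQ$. By \eqref{class2}, \eqref{sup} and \eqref{inner}, we have $\ell,\theta\in\delta\cM$ on $D_{-3/4}$.

\begin{lemma}\label{lem:gap}
\textup{(a)} Fix $-1<r'<r\le0$. If $F$ is holomorphic between $\Lambda_{r'}$ and the axis, and $|F|\le h^{-1/2}$ on $\Lambda_{r'}$, then in $D_r$
\[
|P_{\le0}F|+|P_-F|\le Ch^{-1/2},\qquad |\partial_yP_-F|\le Ch^{-3/2}.
\]
\textup{(b)} If $r'=-3/4$, then in $D_{-1/2}$
\[
|\cK_n[F]|\lesssim h^{-1/2}(1+h)^{-1},\qquad \cK_n[F]-P_-F\in\delta\cQ .
\]
\end{lemma}

\begin{proof}
Let $y\in D_r$ and $y'\in\Lambda_{r'}$. The Lipschitz function $\Re y-r'(d+\frac\kappa2|\Im\xi|)$ vanishes at $y'$ and is comparable to $h$ at $y$. Hence $|y-y'|\asymp h(y)+h(y')$. Also $\Re(y-y')\ge-C$.

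On the half-plane $\Re x\ge-C$, the kernel $k(x)=(e^x-1)^{-1}$ satisfies $|k^{(l)}(x)|\le C|x|^{-1-l}(1+|x|)^{-1}$ for $l\le2$. We have
\[
P_-F=\frac1{2\pi i}\int_{\Lambda_{r'}}k(y-y')F(y')\,dy',\qquad
\int_{\Lambda_{r'}}\frac{h(y')^{-1/2}\,|dy'|}{(h(y)+h(y'))^{1+l}}\le Ch(y)^{-1/2-l}.
\]
Together with $|\hat F(0)|\le C(1+d)^{-1/2}$, this proves (a).

Any two points of $D_{-3/4}$ are joined in it by a path of length comparable to their distance. Since $|e^{L_n}-1|\lesssim\delta$,
\[
|Z_n(y)-Z_n(y')-(y-y')|\lesssim\delta|y-y'| .
\]
This also justifies the contour shift in \eqref{plemelj}. For $l=0,1$ it gives
\[
\big|\partial_y^l\big[k(Z_n(y)-Z_n(y'))-k(y-y')\big]\big|\lesssim\delta\,|y-y'|^{-1-l}(1+|y-y'|)^{-1}.
\]
Integrate as before, and use $e^{L_n}-1\in\delta\cM$ for the factor in front of the integral.
\end{proof}

\begin{proposition}\label{prop:struct}
Equation \eqref{bern} has a real solution for which $V$ has mean zero and extends to $D_{-1/2}$, with
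\begin{equation}\label{Vbound}
|V_y|\lesssim\delta h^{-1/2},\qquad |V|\lesssim\delta(1+d)^{-1/2},\qquad c_n-\tfrac12\in\delta\cM .
\end{equation}
The positive frequency parts of the right sides of \eqref{riemann} are
\begin{align}
\Pi_1&=P_+(c_1\partial_yu_++Q_1)+\sigma^{-1}(\nu u_++\nu_1v_+),\label{Pi1}\\
\Pi_2&=P_+(-c_2\partial_yv_++Q_2)+\sigma^{-1}(\nu_2u_++\nu_3v_+),\label{Pi2}
\end{align}
where $\nu_1,\nu_2,\nu_3$ are constants and $Q_1,Q_2\in\delta^2\cQ$ on $D_{-1/2}$.
\end{proposition}

\begin{proof}
By \eqref{plemelj} and Lemma \ref{lem:gap}, $|\partial_yR_n|\lesssim\delta h^{-1/2}(1+h)^{-1}$. The mean of $B$ vanishes by antisymmetry, so $|\hat R_n(0)-\frac12|\lesssim\delta^2$. With \eqref{osc} we get
\begin{equation}\label{Rn}
R_n-\tfrac12\in\delta\cM\cap\delta\cQ .
\end{equation}
This bounds both $B$ and $B^*$ to the right of the axis. By reflection, they are $\lesssim\delta$ between $\Lambda_{-3/4}$ and $\Lambda_{3/4}$, with derivatives $\lesssim\delta h^{-1/2}$.

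Consider functions that are holomorphic between these two curves, continuous up to them, and real with mean zero on the axis. Give them the norm $\sup h^{1/2}|F|$. In this space \eqref{bern} takes the form
\[
\cV_\gamma-A(\cK_1-\cK_2)[\cV_\gamma]=F,\qquad \|F\|\lesssim\delta .
\]
The operator preserves reality and zero mean, because $(\cK_1-\cK_2)[\cV_\gamma]=2\partial_\gamma\Re\cC[\cV z_\gamma]$. By Lemma \ref{lem:gap}(b) and reflection, its norm is $\lesssim\delta$. A Neumann series gives $\|\cV_\gamma\|\lesssim\delta$. Now \eqref{Veq} extends $V_y$ to $D_{-1/2}$, with $|V_y|\lesssim\delta h^{-1/2}(1+h)^{-1}+\delta^2$. This and \eqref{osc} prove \eqref{Vbound}.

Call a term negligible if it is the sum of a function with nonpositive frequencies and an element of $\delta^2\cQ$. By Lemma \ref{lem:gap}, \eqref{Vbound} and \eqref{Rn}, the terms $c_1\partial_yu_-$, $c_2\partial_yv_-$, $S_1$, $S_2$ are negligible. So are the first three terms on the right of \eqref{Veq}. By \eqref{Geq} and \eqref{Rn},
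\[
\sigma^{-1}\big(\cG+\ell+(iA+\cot\vartheta)\theta\big)\in\delta^2\cQ .
\]
Gravity enters the equation for $u$ as $e^{i\varphi}\cG/(2b\sigma)$. By \eqref{uv}, the coefficient of $u$ in its linear part is $(\cot\vartheta-b)/(4b\sigma)=\nu/\sigma$. This gives \eqref{Pi1} and \eqref{Pi2}.
\end{proof}

\section{The Decaying Part}\label{sec:decay}

Define $v^\sharp=P_+v^\sharp$ by the linear equation
\begin{equation}\label{vsharp}
\partial_\sigma v^\sharp=P_+(-c_2v^\sharp_y+Q_2)+\sigma^{-1}(\nu_2u_++\nu_3v_+).
\end{equation}
Its value at $\sigma_0$ is the function $v_+$ of Proposition \ref{prop:linear}.

\begin{proposition}\label{prop:decay}
For a suitable $K_0(\eta)$, the function $v^\sharp$ extends to $y_*+\Omega_\tau$ and satisfies the second bound in \eqref{class2}. Moreover, $|v^\sharp_y|\lesssim\delta^2|a_\xi|$ for $\tau\ge1/2$.
\end{proposition}

\begin{proof}
We first work in a strip. Write $\|\cdot\|_n$ for the $\cF^n_{d/2}$ norm. On $\Lambda_{3/4}$, \eqref{inner} gives $|\partial_yQ_2|\lesssim\delta^2d^{-1}h^{-1/2}$. By \eqref{fourier},
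\begin{equation}\label{wiener}
\begin{gathered}
\|c_n-\tfrac12\|_0\lesssim\delta,\qquad \|c_n\|_1\lesssim\delta d^{-1/2},\\
\|P_+Q_2\|_1+\sigma^{-1}(\|u_+\|_1+\|v_+\|_1)\lesssim\delta^2d^{-3/2}.
\end{gathered}
\end{equation}
The radius $d/2$ decreases, and $-\frac12\partial_y$ damps positive frequencies. So \eqref{product} gives
\[
\frac d{d\sigma}\|v^\sharp\|_1+\big(\tfrac12-\|c_2-\tfrac12\|_0\big)\|v^\sharp\|_2\lesssim\delta d^{-1/2}\|v^\sharp\|_1+\delta^2d^{-3/2}.
\]
The same inequality holds for Galerkin truncations, which gives existence. Its homogeneous version gives uniqueness. The initial norm is $\lesssim e^{-d_0/2}$, and $\int\delta d^{-1/2}d\sigma\lesssim\delta^{1/2}$. By Gronwall's inequality,
\begin{equation}\label{vstrip}
\|v^\sharp\|_1\lesssim\delta^2d^{-1/2}.
\end{equation}

In the strip $0\le\Re y<d/2$, equation \eqref{vsharp} reads $\partial_\sigma v^\sharp+c_2v^\sharp_y=F_2$, where
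\[
F_2=P_{\le0}\big((c_2-\tfrac12)v^\sharp_y\big)+Q_2-P_{\le0}Q_2+\sigma^{-1}(\nu_2u_++\nu_3v_+).
\]
This function is holomorphic in all of $D_0$. For its first term use \eqref{vstrip} and $ke^{-k(d/2+\Re y)}\le C/(d+\Re y)$. For the others use Lemma \ref{lem:gap}(a) and \eqref{class2}. We obtain
\[
|\partial_yF_2|\lesssim\frac{\delta^3}{d^{1/2}(d+\Re y)}+\delta^2\big((1+h^{-1/2})|a_\xi|+h^{-3/2}\big).
\]

Fix a time $\sigma$ and a point of $D_0$, and let $h_1$ be the value of $d+\Re y$ there. Follow the characteristic $dy/d\sigma=c_2$ backwards, until it meets the axis or reaches time $\sigma_0$. In the variable $\xi$ its velocity is close to $1$, so it stays in $\Omega_\tau$. The journey lasts at most $3h_1$, and $d+\Re y\ge h_1/2$ throughout.

Integration along these curves extends $v^\sharp$ to $D_0$. The extension is holomorphic, since for nearby points the integration can be started at a common time, either inside the strip or at $\sigma_0$.

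Along a characteristic, $\frac d{d\sigma}v^\sharp_y=-(\partial_yc_2)v^\sharp_y+\partial_yF_2$. Since $|a_\xi|\le C|e^\xi|(1+|\Re\xi|^{-1/2})$, we have $\int|a_\xi|\,d\sigma\le C$. Therefore
\[
\int|\partial_yc_2|\,d\sigma\lesssim\delta^{1/2},\qquad \int|\partial_yF_2|\,d\sigma\lesssim\delta^2(1+h_1^{-1/2}).
\]
If the characteristic starts on the axis, its starting value is controlled by \eqref{vstrip}. If it starts at time $\sigma_0$, then $\Re\xi\le C-(\sigma-\sigma_0)/2$ there, and we use \eqref{start}. In either case,
\begin{equation}\label{vfinal}
|v^\sharp_y|\le C\delta_0e^{-(\sigma-\sigma_0)/2}+C'\delta^2(1+h_1^{-1/2}).
\end{equation}
Here $C'$ depends on $\eta$ and $K_0$, while $C$ depends on neither.

In $D_1$ we have $|e^\xi|\asymp1$, $|a_\xi|\asymp1/j$ and $1+h_1^{-1/2}\lesssim\min(1/j,N^{1/2}m)$. Choose $K_0$ so that the first term of \eqref{vfinal} is at most half the bound in \eqref{class2} there. For small $\delta$, the same is then true of the second term. The functions $v^\sharp_y/a_\xi$ and $e^{-\xi}v^\sharp_y$ are periodic and holomorphic in $\Omega_\tau$, and bounded as $\Re\xi\to-\infty$. The maximum principle carries the bounds from $D_1$ to all of $\Omega_\tau$. For $\tau\ge1/2$ the first term of \eqref{vfinal} is exponentially small in $N$, which gives the last claim.
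\end{proof}

\section{The Growing Part}\label{sec:grow}

Write $\Pi_1=c_1\partial_yu_++\nu u_+/\sigma+F_1$, where
\[
F_1=\nu_1v_+/\sigma+Q_1-P_{\le0}\big(Q_1+(c_1-\tfrac12)\partial_yu_+\big).
\]
By \eqref{wdef}, the equation $\partial_\sigma u_+=\Pi_1$ is equivalent, at fixed $y$, to
\begin{equation}\label{weq}
\partial_\tau w=\frac{c_1}{\tau'}w_y+f,\qquad f=-\frac1{2\tau'^2}\Big[e^{-u_+}F_1+\frac\nu\sigma\big((1+u_+)e^{-u_+}-1\big)\Big].
\end{equation}
The choice of $\tau$ has removed the linear gravity term in $u_+$. The right side of \eqref{weq} equals $-e^{-u_+}\Pi_1/(2\tau'^2)-\nu w/(\sigma\tau')$, so it has only positive frequencies.

Let $\mathcal E=e^{u_+-u-v}$, and let $q(\tau)$ and $V_0(\tau)$ be the values of $\mathcal E$ and $V$ at $\xi=0$. Then $c_1/\tau'=\Sigma+qw+r$, where
\[
\Sigma=\frac1{\tau'}\Big(\frac q2+\frac{iV_0}b\Big),\qquad r=\frac1{\tau'}\Big((\tfrac12+\tau'w)(\mathcal E-q)+\frac ib(V-V_0)\Big).
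\]
By \eqref{class2}, \eqref{sup}, \eqref{inner} and \eqref{Vbound}, on $D_{-1/4}$ we have
\begin{equation}\label{EV}
|\mathcal E-1|+|V|\lesssim\delta\min(1,m),\qquad |\mathcal E_\xi|+|V_\xi|\lesssim\delta m .
\end{equation}
In particular $|\mathcal E-q|\,|w_\xi|\lesssim\delta m\min(|\xi|,1)/j\lesssim\delta m$. By Lemma \ref{lem:gap}(a), $F_1-\nu_1v_+/\sigma\in\delta^2\cQ$ there.

Put $L=N^{1/8}$, which exceeds every constant depending on $\eta$. On $D_{-1/4}$ we conclude that
\begin{equation}\label{coef}
\begin{gathered}
|q-1|\le\eta,\qquad r(0,\tau)=0,\qquad |r|\le L\min(1,m),\qquad |r_\xi|+|f|\le Lm,\\
|f_\xi|\le L\big(m/j+(Ns+|\xi|)^{-3/2}\big),\qquad L\int_0^1m\,d\tau\le\eta .
\end{gathered}
\end{equation}

We now solve a perturbed Burgers equation in the variable $\xi$. One complex condition on the data makes the characteristics focus on $\xi=0$ exactly at $\tau=1$.

\begin{proposition}\label{prop:burgers}
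There is a number $k_*=1+O(\eta)$, determined by $q,r,f$, with the following property. Let $w_0(\xi)=e^\xi(1+O(\eta))$ be periodic and holomorphic for $\Re\xi\le4$, with $w_0'(0)=k_*$. Then the problem
\begin{equation}\label{burgers}
\partial_\tau w^\sharp=\big(q\,(w^\sharp-w^\sharp(0,\tau))+r\big)w^\sharp_\xi+f,\qquad w^\sharp(\cdot,0)=w_0,
\end{equation}
has a periodic holomorphic solution in the interior of $D_{-1/4}$ for $0\le\tau<1$. It satisfies
\begin{equation}\label{burgersbound}
w^\sharp(0,\tau)=1+O(\eta),\qquad w^\sharp_\xi=a_\xi+O(\eta/j).
\end{equation}
\end{proposition}

\begin{proof}
Extend $r$ and $f$ to all $\xi$ by making them constant on horizontal half-lines outside $D_{-1/4}$. They remain Lipschitz in $\xi$. For a label $\beta$ with $\Re\beta\le2$, solve
\[
\dot\xi=-qH-r(\xi),\quad \dot H=f(\xi)-f(0),\qquad \xi(0)=\beta,\quad H(0)=w_0(\beta)-w_0(0).
\]
While the trajectory remains in the interior of $D_{-1/4}$, it is holomorphic in $\beta$. Then $J=\xi_\beta$ and $K=H_\beta$ satisfy
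\begin{equation}\label{JK}
\dot J=-qK-r_\xi J,\qquad \dot K=f_\xi J,\qquad J(0)=1,\quad K(0)=w_0'(\beta).
\end{equation}
The unperturbed trajectories are $Y(\beta,\tau)=\beta-\tau(e^\beta-1)$.

\emph{Step 1: the label $\beta=0$.} Here $\xi=H=0$ and $|f_\xi|\le2Lm/s$. By \eqref{coef}, the system
\[
J=\int_\tau^1(qK+r_\xi J),\qquad K=1-\int_\tau^1f_\xi J
\]
is a contraction in the norm $\sup|J|/s+4\sup|K|$. Its solution has $J=s(1+O(\eta))$ and $K=1+O(\eta)$. Let $k_*=K(0)/J(0)$. If $w_0'(0)=k_*$, then the solution $(J_*,K_*)$ of \eqref{JK} at $\beta=0$ is a multiple of this one. Thus
\[
J_*=s(1+O(\eta)),\qquad K_*=1+O(\eta).
\]

\emph{Step 2: labels with $|\beta|\le s/16$.} Suppose that $|J|\le2s$ on these discs up to some time. Then $|\xi|\le s^2/8$, so the trajectories are inside the domain. On the disc, the holomorphic functions $f_\xi J$ and $r_\xi J/s$ are $O(Lm)$. By the Schwarz lemma, they differ from their values at $\beta=0$ by $O(Lm|\beta|/s)$. Hence
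\[
K-K_*=e^\beta-1+O(\eta|\beta|)+O\Big(|\beta|\int_0^\tau\frac{Lm}s\Big).
\]
By Fubini's theorem, the time integral of $\int_0^\tau Lm/s$ is at most $\eta$. So $J-J_*=-\tau(e^\beta-1)+O(\eta|\beta|)$. We obtain
\begin{equation}\label{core}
J=1-\tau e^\beta+O(\eta s),\qquad K=e^\beta+O(\eta),
\end{equation}
where the second bound comes directly from $\dot K=O(Lm)$. This improves the assumption $|J|\le2s$, which therefore holds for all $\tau<1$.

\emph{Step 3: positions, for all labels.} Let $\iota=\min(|\beta|,1)$. We claim that
\begin{equation}\label{C0}
\xi=Y(\beta,\tau)+O(\eta\iota(s+\iota)),\qquad H=e^\beta-1+O(\eta\iota).
\end{equation}
If $|\beta|\ge1/16$, this follows from $|r|,|f|\le Lm$. If $|\beta|\le s/16$, integrate \eqref{core} in $\beta$.

In the remaining case, start at the time when $s=16\iota$. From then on $Y=O(\iota^2)$. As long as $\xi=O(\iota^2)$, integration of \eqref{coef} along a segment from $0$ gives
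\[
|r|\le CLm\iota^2,\qquad |f(\xi)-f(0)|\le CL\Big(m\iota+\min\big(\iota^2(Ns)^{-3/2},(Ns)^{-1/2}\big)\Big).
\]
The minimum has time integral at most $4\iota/N$. So $H$ changes by $O(\eta\iota)$ and $\xi-Y$ changes by $O(\eta\iota^2)$. A continuity argument proves \eqref{C0}.

\emph{Step 4: inverting the flow.} Fix $\tau_1<1$ and an interior point $\xi_1$ of $D_{-1/4}$. Let $\beta_1=\xi_1+\tau_1(a(\xi_1,\tau_1)-1)$. Then $e^{\beta_1}=a(\xi_1,\tau_1)$, $\Re\beta_1\le1$ and $Y(\beta_1,\tau_1)=\xi_1$.

By Lemma \ref{lem:out}, the backward solution of $\dot\xi=1-a$ from this point stays in $\Omega_\tau$. By \eqref{model}, $a$ is constant on it, so it equals $Y(\beta_1,\tau)$. Let $j_\tau$ be the value of $j$ on this curve. Lemma \ref{lem:model} gives
\[
j_\tau\asymp s+\min(|\beta_1|,1)\asymp|1-\tau e^{\beta_1}| .
\]

Let $\Delta$ be the disc about $\beta_1$ whose radius is a small fixed multiple of $j_{\tau_1}$. Since $Y_{\beta\beta}$ is bounded, $|Y(\beta,\tau_1)-\xi_1|\asymp j_{\tau_1}|\beta-\beta_1|$ on $\Delta$. The error in the first formula of \eqref{C0} is $O(\eta j_{\tau_1}^2)$ there. So $\beta\mapsto\xi(\beta,\tau_1)$ has degree one over $\xi_1$ on $\Delta$, and every preimage $\beta\in\Delta$ satisfies $\beta=\beta_1+O(\eta j_{\tau_1})$. For such a preimage and $\tau\le\tau_1$,
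\[
\xi=Y(\beta_1,\tau)+O(\eta j_\tau^2),\qquad H=e^{\beta_1}-1+O(\eta j_\tau).
\]

The point $Y(\beta_1,\tau)$ is at distance at least $j_\tau^2/C$ from the boundary of the region in Lemma \ref{lem:model}. Hence, along the trajectory, $j\asymp j_\tau$ and $H=a(\xi,\tau)-1+O(\eta j)$. Thus Lemma \ref{lem:out} applies, and there is no last time before $\tau_1$ at which the trajectory meets $\partial\Omega_\tau$. It cannot meet $\Lambda_{-1/4}$ either. Indeed, in the variable $\xi$ that curve moves to the right with speed $\gtrsim N$, while $|\dot\xi|\le C+L$. So the trajectory lies in the interior of $D_{-1/4}$ on $[0,\tau_1]$.

We may now use \eqref{JK}. For $s\ge16\iota$ we already have \eqref{core}. For $s\le\min(1,16\iota)$ we have $j\asymp\iota$ and $Ns+|\xi|\ge(Ns+\iota^2)/C$. As long as $J=O(\iota)$,
\[
|\dot K|\le CL\big(m+\iota(Ns+\iota^2)^{-3/2}\big),\qquad |r_\xi J|\le CLm\iota .
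\]
These have time integrals $O(\eta)$ and $O(\eta\iota)$. By continuity,
\begin{equation}\label{C1}
K=e^{\beta_1}+O(\eta),\qquad J=1-\tau e^{\beta_1}+O(\eta j_\tau).
\end{equation}
In particular $J\ne0$. Each preimage has local degree one, so there is exactly one in $\Delta$.

With this label, define
\[
w^\sharp(\xi_1,\tau_1)=w_0(0)+\int_0^{\tau_1}f(0,\tau)\,d\tau+H(\beta,\tau_1).
\]
By uniqueness of the label and the implicit function theorem, $w^\sharp$ is periodic, holomorphic in $\xi$ and $C^1$ in $\tau$. The label is constant along trajectories, and the label of $\xi_1=0$ is $0$. So $w^\sharp$ solves \eqref{burgers}. Finally $w^\sharp_\xi=K/J$, and \eqref{burgersbound} follows from \eqref{model}, \eqref{coef} and \eqref{C1}.
\end{proof}

\begin{lemma}\label{lem:project}
The function $P_+w^\sharp$ is holomorphic in $\Omega_\tau$, and $\partial_\xi P_+w^\sharp=a_\xi(1+O(\eta))$ there.
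\end{lemma}

\begin{proof}
On $D_0$, $P_+w^\sharp$ equals $w^\sharp-P_{\le0}w^\sharp$. To the left of the axis it is given by its Fourier series. Let $F=w^\sharp_\xi-a_\xi$. On $\Lambda_{-1/8}$ we have $j^2\asymp\min(h,1)\asymp h/(1+d)$. By \eqref{burgersbound} and Lemma \ref{lem:gap}(a),
\[
|P_{\le0}F|\le C\eta\min(h,1)^{-1/2}\le C\eta/j\qquad\text{in }D_0 .
\]
So $P_+F/a_\xi=O(\eta)$ in $D_1$. The maximum principle gives the same bound in $\Omega_\tau$.
\end{proof}

\section{Proof of Theorem}\label{sec:proof}

\emph{The fixed point.} Given an element of $\cX$, let $w_{\rm in}(y)$ be obtained from the function $u_+$ of Proposition \ref{prop:linear} through \eqref{wdef}. Since $\tau'(\sigma_0)=(1+\nu)\delta_0(1+O(\eta))$, we have $w_{\rm in}=e^{y-d_0}(1+O(\eta))$. By Rouch\'e's theorem, the equation $w_{\rm in}'(y_0)=k_*$ has exactly one root with $|y_0-d_0|<1/2$, and $y_0=d_0+O(\eta)$.

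Apply Proposition \ref{prop:burgers} with $w_0=w_{\rm in}(y_0+\cdot)$, and put $\Sigma^\sharp=\Sigma+qw^\sharp(0,\tau)$. By \eqref{EV} and \eqref{burgersbound},
\[
|\Sigma^\sharp-\tfrac12\partial_\tau\sigma_N|\lesssim1,\qquad \int_0^1\Sigma^\sharp\,d\tau=\tfrac12(\sigma_*-\sigma_0)+1+O(\eta).
\]
Define
\begin{align*}
\sigma_*^\sharp&=\sigma_*+2\Re\Big(y_0-\int_0^1\Sigma^\sharp\Big)=N+O(\eta),\\
y_*^\sharp(\tau)&=\Re\int_\tau^1\Sigma^\sharp+i\Im\Big(y_0-\int_0^\tau\Sigma^\sharp\Big).
\end{align*}
Then $y_*^\sharp$ satisfies \eqref{class1}. Regard $v^\sharp$ as a function of $\xi=y-y_*$ and $\tau$. By Proposition \ref{prop:decay} and Lemma \ref{lem:project}, the map
\[
(\sigma_*,y_*,w,v_+)\longmapsto(\sigma_*^\sharp,y_*^\sharp,P_+w^\sharp,v^\sharp)
\]
sends $\cX$ into itself.

Give $\cX$ the topology of uniform convergence for $y_*$ and locally uniform convergence for $w,v_+$. It is a nonempty closed convex subset of a Fr\'echet space. By their equations, the images have locally bounded time derivatives, uniformly over $\cX$. So the range is relatively compact, by the theorems of Montel and Arzel\`a--Ascoli.

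To check continuity, take a convergent sequence in $\cX$. Our contours lie in the interior of the domains, so $c_n,Q_n,q,r,f$ converge locally uniformly. By their Lipschitz bounds, the extended $r,f$ converge uniformly for $\tau\le\tau_1<1$. Any limit point of $v^\sharp$ solves the limiting problem \eqref{vsharp}, whose solution is unique. By dominated convergence in Step 1 of Proposition \ref{prop:burgers}, $k_*$ converges. Hence so do $y_0$ and the trajectories. A limit of the labels in Step 4 is a preimage in $\Delta$, so it is the unique one. Thus $w^\sharp$ converges, and so do $\sigma_*^\sharp$ and $y_*^\sharp$.

The Schauder--Tychonoff theorem now provides a fixed point.

\emph{The fixed point is a solution.} At the fixed point, $y_*(0)=y_0$ and $\partial_\tau y_*=-\Sigma^\sharp$. Equation \eqref{vsharp} says that $\partial_\sigma v_+=\Pi_2$. Write $w^\sharp=w+\phi$, where $\phi=P_{\le0}w^\sharp$. At fixed $y$, equation \eqref{burgers} becomes
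\[
\partial_\tau w^\sharp=(c_1/\tau'+q\phi)\,w^\sharp_y+f .
\]
The right side of \eqref{weq} has only positive frequencies, so
\[
\partial_\tau\phi=P_{\le0}\big(c_1\phi_y/\tau'+q\phi w^\sharp_y\big),\qquad \phi|_{\tau=0}=0 .
\]
On negative frequencies $\frac12\partial_y$ is a damping term. Hence
\[
\frac d{d\tau}\|\phi\|_{\cF^0_0}+\frac1{\tau'}\big(\tfrac12-\|c_1-\tfrac12\|_{\cF^0_0}\big)\|\phi\|_{\cF^1_0}\le2\|w^\sharp\|_{\cF^1_0}\|\phi\|_{\cF^0_0}.
\]
The bracket is positive by \eqref{wiener}, and $\|w^\sharp\|_{\cF^1_0}$ is locally bounded for $\tau<1$. So $\phi=0$, and $\partial_\sigma u_+=\Pi_1$.

Thus $\ell$ and $\theta$ satisfy the positive frequency parts of their equations. These equations are real on the axis. So the first equation of \eqref{Leq} holds up to a function of time:
\[
b\,\partial_\sigma e^{L_1}=\partial_\gamma\mathcal Z+C(\sigma)e^{L_1}.
\]
Taking the mean gives $C(\sigma)=0$. We choose the translation of the curve so that \eqref{zsigma} holds. Equation \eqref{bern} holds by construction. At time $\sigma_0$ the solution agrees with that of Proposition \ref{prop:linear}. We have obtained an analytic solution on $[0,T)$, where
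\[
T^2=\sigma_*=N+O(\eta).
\]

\emph{Uniqueness.} Suppose that another analytic solution agrees with ours up to a time $t_2<T$. Take $\lambda=0$ for both, starting from our parametrization at $t_2$. By Proposition \ref{prop:linear} and \eqref{fourier}, the corresponding $X$ and $\tilde X$ are small in $\cF^0_\varrho$ near $t_2$, for some $\varrho>0$. By \eqref{Xeq} and \eqref{product},
\[
\frac d{dt}\|X-\tilde X\|_{\cF^0_\varrho}\le(C'+\dot\varrho)\|X-\tilde X\|_{\cF^1_\varrho}+C'\|X-\tilde X\|_{\cF^0_\varrho}
\]
with a finite $C'$. Taking $\dot\varrho=-C'$ shows that the solutions agree beyond $t_2$.

\emph{The singularity.} The bound on the slope follows from Proposition \ref{prop:linear} and \eqref{sup}, with one fixed value of $\eta$. On the axis, \eqref{Leq} gives $|\partial_\sigma L_1|\lesssim\delta d^{-1/2}$, which is integrable in time. So $z_\gamma$ converges uniformly as $t\uparrow T$. By Vitali's theorem, $w$ and $v_+$ converge in $\Omega_1$, and their bounds persist.

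Place the origin of $\gamma$ at $\Im y_*$, so that the axis is $\xi=-d+i\gamma$. At time $T$ all its points with $\gamma\notin2\pi\mathbb Z$ lie in $\Omega_1$, and $|\partial_\gamma L_1|\lesssim\delta|\gamma|^{-1/2}$ for $|\gamma|\le\pi$. This proves (ii).

By \eqref{uv}, \eqref{wdef}, Proposition \ref{prop:decay} and Lemma \ref{lem:project}, for $0\le T^2-t^2\le1$ we have
\begin{equation}\label{theta}
\partial_\xi\theta_+=\frac{(1+\nu)e^{-i\varphi}}{T^2}\,a_\xi\,\big(1+O(\eta)\big)\qquad\text{in }\Omega_\tau .
\end{equation}
For $|\zeta|\le1$, the expansion of $\mathcal T$ gives $a_\xi=(2\xi_b-2\xi)^{-1/2}+O(1)$. Also $2d=(T^2-t^2)(1+O(\eta))$ and $\xi_b\lesssim\delta^2(T^2-t^2)$. Hence $2\xi_b-2\xi=\zeta(1+O(\eta))$. Since $\theta_\gamma=-2\Im\partial_\xi\theta_+$, we obtain \eqref{curv} with $O(\eta)$ in place of $o(1)$.

In particular, the curvature at $\gamma=0$ tends to infinity as $t\uparrow T$. So $T$ is the maximal lifespan, and it does not depend on $\eta$.

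At time $T$ we have $a=\mathcal T(e^\xi)$. Compute the Fourier coefficients of \eqref{theta} on $\Lambda_1$. The error contributes $O(\eta T^{-2}k^{-3/2})$ to $\hat\theta(k,T)$, while $k^{k-1}/(e^kk!)\asymp k^{-3/2}$. This gives (iv) with relative error $O(\eta)$.

Finally, let $\eta$ tend to zero sufficiently slowly as $\epsilon\to0$. This proves (i), (iii) and (iv). \qed

\end{document}
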